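\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\ext{{\mathcal E}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cN{{\mathcal N}}
\def\fp{{\mathfrak p}}
\def\fr{{\mathfrak r}}
\def\one{{\mathbf 1}}
\def\de{{\delta}}
\def\la{{\lambda}}
\def\ve{{\varepsilon}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\disc}{disc}

\newtheorem{thmnr}{Theorem}[section]
\newtheorem{propnr}[thmnr]{Proposition}
\newtheorem{lemnr}[thmnr]{Lemma}
\theoremstyle{definition}
\newtheorem{definr}[thmnr]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Counterexamples for perturbed hyperbolic paraboloids]{Counterexamples to the Fourier restriction conjecture for perturbed hyperbolic paraboloids in high dimensions}
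\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fourier restriction conjecture, in its general form, predicts the same range of estimates for all hypersurfaces of non-vanishing Gaussian curvature, whatever the signs of their principal curvatures. We disprove this form of the conjecture in every sufficiently high dimension $n$. There is a $C^\infty$ perturbation of a hyperbolic paraboloid for which the conjectured $L^q\to L^r$ extension estimates on the scaling line fail whenever $2n/(n-1)<r<2+(8/3-o(1))/n$. Moreover, for every $N$ there is a $C^N$ perturbation for which even the $L^\infty\to L^r$ estimate fails for some $r>2n/(n-1)$. The perturbations depend only on the variables of an isotropic subspace and leave the Hessian determinant unchanged. They are built from Gauss sums and towers of number fields of bounded root discriminant.
\end{abstract}

\maketitle

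\tableofcontents

\section{Introduction}\label{intro}

Let $S$ be a compact piece of a smooth hypersurface in $\R^n$ with non-vanishing Gaussian curvature, and let $d\sigma$ be its surface measure. In adjoint form, the restriction problem of E. M. Stein \cite{St79} asks for which exponents one has
\begin{equation}\label{restr}
\|\widehat{f\,d\sigma}\|_{L^r(\R^n)}\le C\|f\|_{L^q(S,d\sigma)}.
\end{equation}
Constant functions and Knapp's example lead to the necessary conditions
\begin{equation}\label{range}
r>r_0:=\frac{2n}{n-1},\qquad \frac{n-1}{q'}\ge\frac{n+1}{r}.
\end{equation}
The pairs for which equality holds in the second condition form the {\it scaling line}. The restriction conjecture asserts that \eqref{range} is also sufficient. Its model case is the sphere, but it is customarily stated for every $S$ as above, with no condition on the signs of the principal curvatures; see for instance \cite[Conjecture 1.1]{DW} for the diagonal form, and the discussion in \cite[Section 1.1]{CS}, which includes the scaling line. The Stein--Tomas theorem \cite{To}, \cite{St86} confirms it, for all signatures, when $r\ge 2+4/(n-1)$.

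For positive principal curvatures there has been decisive progress very recently. The estimate \eqref{restr} with $q=r>3$ is proved for all such surfaces in $\R^3$ in the preprint \cite{OAI}. The full range \eqref{range} for the sphere in every dimension is obtained in a preprint by P.-h. Chung \cite{Ch}, which builds on work of OpenAI on local smoothing.

The study of hyperbolic surfaces beyond the Stein--Tomas range began with the theorems of S. Lee \cite{L} and A. Vargas \cite{V} on the saddle $xy$, for $r>10/3$. The scaling line was added by B. Stovall \cite{Sto}. S. Buschenhenke, D. M\"uller and A. Vargas \cite{BMV20} then treated the graph of $xy+y^3/3$, as the first case of the family $xy+h(y)$ (see also \cite{BMV19}). They pointed out that the anisotropic dilations which preserve the saddle can turn a small perturbation $h$ into the dominant term. Off the scaling line, \eqref{restr} was later proved for all smooth hyperbolic surfaces in $\R^3$, for $r>13/4$ by the same authors \cite{BMV23} and by S. Guo and C. Oh \cite{GO}, and for $r>22/7$ by S. Guo, D. Liu and Y. Xi \cite{GLX}, following work of C. Demeter and S. Wu \cite{DW} on the saddle. For the saddle itself see also the recent preprint \cite{HP}. S. Craig and B. Stovall \cite{CS} have reached the scaling line for $r>22/7$ under a finite type hypothesis. In higher dimensions, estimates which depend on the signature are due to J. Hickman and M. Iliopoulou \cite{HI} and, for hyperbolic paraboloids, to A. Barron \cite{Ba}.

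\medskip

The purpose of this article is to show that in high dimensions the phenomenon observed in \cite{BMV20} is strong enough to destroy the conjectured estimates. Put $d:=n-1$, fix an integer $1\le\nu\le d/2$, and write $z=(x,y,w)\in\R^\nu\times\R^\nu\times\R^{d-2\nu}$. For a real function $h$ on $\R^\nu$ we consider the graph $S_h$ of
\begin{equation}\label{phase}
\phi_h(z):=x\cdot y+|w|^2+h(y)
\end{equation}
over the cube $Q:=[0,1]^d$. For every $h\in C^2$, the Hessian of $\phi_h$ has the constant determinant $(-1)^\nu2^{d-2\nu}$, and exactly $\nu$ negative eigenvalues. With $e(s):=e^{2\pi is}$, estimate \eqref{restr} for $S_h$ is equivalent to the boundedness from $L^q(Q)$ to $L^r(\R^n)$ of
$$
\ext_hf(\xi,t):=\int_Qf(z)\,e\big(\xi\cdot z+t\phi_h(z)\big)\,dz,\qquad(\xi,t)\in\R^d\times\R.
$$

Our main result reads as follows.

\begin{thmnr}\label{mainresult}
For every $0<\ve<2/3$ there is an $n_0$ such that the following hold for all $n\ge n_0$, with $\nu=\lfloor d/2\rfloor$.
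\begin{itemize}
\item[(a)] There is an $h\in C^\infty(\R^\nu)$ such that \eqref{restr} fails for $S_h$ at every point of the scaling line with
$$
\frac{2n}{n-1}<r<2+\frac{8/3-\ve}{n}.
$$
\item[(b)] For every integer $N\ge2$ there are an $h\in C^N(\R^\nu)$ and an $r>2n/(n-1)$ such that \eqref{restr} fails for $S_h$ with $q=\infty$, and hence with every $q$.
\end{itemize}
\end{thmnr}

Since $r_0=2+2/(n-1)$, the interval in (a) is asymptotically one third of the gap between $r_0$ and the Stein--Tomas exponent. In fact, any fixed positive proportion of negative curvatures leads to a counterexample. We shall prove the following more precise statement, in which $B_R$ is the ball of radius $R$ about the origin of $\R^n$.

\begin{thmnr}\label{general}
For every $0<\ve<1/4$ there is a constant $C_\ve>0$ with the following property. Assume that $2\ve d+C_\ve<\nu\le d/2$, so that
$$
r_1:=2+\frac{4(1-\ve)}{2d-\nu+C_\ve}>r_0.
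$$
\begin{itemize}
\item[(a)] There is an $h\in C_c^\infty(\R^\nu)$ such that $\ext_h$ is unbounded from $L^q(Q)$ to $L^r(\R^n)$ whenever $r_0<r<r_1$ and $d/q'=(d+2)/r$. Given any function $\omega\ge1$ with $\omega(R)=R^{o(1)}$ as $R\to\infty$, one can arrange in addition that
\begin{equation}\label{subpoly}
\limsup_{R\to\infty}\ \omega(R)^{-1}\|\ext_h\|_{L^\infty(Q)\to L^{r_0}(B_R)}=\infty.
\end{equation}
\item[(b)] There is a $c=c(\ve,d,\nu)>0$ such that for every $N\ge2$ there is an $h\in C_c^N(\R^\nu)$, smooth away from the origin, for which $\ext_h$ is unbounded from $L^\infty(Q)$ to $L^r(\R^n)$ whenever $r_0\le r<r_0+c/N$.
\end{itemize}
\end{thmnr}

\noindent{\bf Remarks.} (i) By \eqref{subpoly}, the factor $R^\ve$ in the local form of the conjecture cannot be replaced, for all smooth $S$, by a power of $\log R$ or by any other fixed subpolynomial function.

(ii) Part (b) is not caused by a lack of Fourier decay. If $N\ge d/2+1$ and $f$ is a tensor product of smooth bump functions supported in $Q$, then $\ext_hf$ decays at the usual rate $|(\xi,t)|^{-d/2}$. To see this, integrate by parts when $|\xi|\gg|t|$, and integrate first in $x$ and $w$ otherwise.

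(iii) The theorems say nothing against the conjecture for convex or analytic hypersurfaces, nor against the estimates strictly off the scaling line for $C^\infty$ hypersurfaces. The dimension $n_0$ given by the proof is enormous, and we do not know whether a counterexample exists in $\R^3$.

\medskip

Let us outline the proof. The dilations $(x,y,w)\mapsto(\de x,y,\de^{1/2}w)$ relate $\phi_{\de h}$ to $\de\phi_h$, and on the scaling line they do not change operator norms. Hence there is no cost in making $h$ as small as we like in any $C^N$ norm. It is therefore enough to find rough perturbations for which the extension operator is large. This is the content of the next theorem.

\begin{thmnr}\label{onescale}
For every $0<\ve<1/4$ there is a constant $C_0=C_0(\ve)>0$ such that the following holds for all $1\le\nu\le d/2$. For an unbounded set of $\la\ge2$ there are a real function $h\in C_c^\infty((0,1)^\nu)$, a function $f$ on $Q$ with $|f|\le1$, and a set $\Omega\subset B_{\la^2}$ such that
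\begin{equation}\label{concentration}
|\Omega|\le\la^{d-\nu/2+C_0},\qquad\int_\Omega|\ext_hf|^2\ge\la^{1-\ve},
\end{equation}
and $\|h\|_{C^N}\le C_{d,N}\,\la^{d+3+2N}$ for every $N$.
\end{thmnr}

The compression in \eqref{concentration} is of the kind found by J. Bourgain \cite{Bo91} for oscillatory integrals with variable coefficients (see also \cite{HI}). His example needs a term in the phase which is quadratic in $t$, whereas the phase of an extension operator is linear in $t$. We shall imitate such a term by means of a rapidly oscillating random $h$, which encodes the motion of an auxiliary wave on a lattice. That wave must stay on a quadric whose level grows like the {\it fourth} power of time. Over a finite field we construct such a wave exactly, from Gauss sums.

To pass to the real numbers we use number fields of large degree and bounded root discriminant in which some fixed primes split completely. The idea of using such fields to turn a local gain into a power gain is taken from OpenAI's disproof of the unit distance conjecture, as presented in \cite{A+}; see also \cite{Po}. Projections of lattices of high rank, and the gluing of perturbations at different scales, were used by H. Cairo and R. Zhang \cite{CZ} to obtain power losses in the Mizohata--Takeuchi inequality; for that problem see also \cite{C+}.

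\medskip

\noindent{\bf Guide to the reader:} Section \ref{sect:admissible} explains the mechanism, collects the required properties of the auxiliary wave in the notion of an {\it admissible system}, and solves the finite field prototype. Admissible systems are constructed in Section \ref{sect:fields}. Theorem \ref{onescale} is proved in Section \ref{sect:random}, and Theorems \ref{mainresult} and \ref{general} in Section \ref{sect:glue}. The last two sections contain no number theory and can be read directly after Subsection \ref{precise}.

\medskip

\noindent\textsc{Convention:} We write $A\lesssim B$ if $A\le CB$ with a constant which may depend on $\ve$ and $d$, but not on $\la$. Characters are always unitary. Fourier transforms are taken with the kernel $e(-\xi\cdot z)$, and $\check u$ is the inverse transform of $u$. The dual of a lattice $\Lambda$ is denoted by $\Lambda^*$, and tori carry their Haar probability measures. A map $A$ from $\Lambda$ to a vector space is {\it affine} if $A-A(0)$ is additive.

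\section{Compression of waves and admissible systems}\label{sect:admissible}

\subsection{The mechanism: an informal discussion}\label{informal}
Suppose that $d=2\nu$, and split $x=(x',x'')$ and $y=(y',y'')$ into halves. Given a square matrix $A$, let $f_A$ be a bump function multiplied by $e(\la(x'\cdot x''+y'\cdot Ay''))$. At time $t=\la s$, the quadratic part of the phase in $\ext_0f_A$ is $\la$ times
\begin{equation}\label{square}
\begin{split}
&x'\cdot x''+y'\cdot Ay''+s(x'\cdot y'+x''\cdot y'')\\
&\qquad=(x'+sy'')\cdot(x''+sy')+y'\cdot(A-s^2I)y''.
\end{split}
\end{equation}
If the kernel of $A-s^2I$ has half the full dimension, then this form has a null space of dimension $d/4$. The wave then occupies a volume $\la^{3d/4}$ instead of $\la^d$. For fixed $A$ this happens at only a few values of $s$, so we would like $A$ to move with time.

A perturbation $h$ multiplies $f$ by $e(th(y))$. We shall see in Lemma \ref{random} that a suitable random $h$ has the effect of choosing a matrix $A(\theta)$ at random. Here $A$ is any affine function on a lattice, and $\theta$ is distributed according to $|\Phi_t(\theta)|^2$, where $\Phi_t$ is a free wave on that lattice with an arbitrary dispersion relation.

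One cannot expect a free wave to follow the parabola $A=s^2I$. There are, however, affine families of traceless matrices for which $A(\theta)^2=G(\theta)I$, with any prescribed quadratic polynomial $G$. For these, the single equation
$$
G(\theta)=s^4
$$
gives the desired kernel. A classical free particle cannot satisfy it either, because $G$ is only quadratic along a line. The main point of this article is that a fraction $\la^{-\ve}$ of the mass of a wave can.

By duality, this is a lower bound for a maximal function of Carleson type. The construction below was in part suggested by Bourgain's use of Gauss sums for the Schr\"odinger maximal function \cite{Bo16}.

\subsection{Precise definition of admissible systems}\label{precise}
Consider the following data:
\begin{itemize}
\item a lattice $\Lambda$ of any rank, with dual torus $\T$;
\item an affine map $A$ from $\Lambda$ to the real $2M\times2M$ matrices;
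\item a finite set $Z\subset[-1,1]\times\Lambda$;
\item a measurable function $F$ on $\T$ with $|F|=\one_Y$, where $|Y|>0$;
\item probability measures $\mu_\zeta$ on $\R$, $\zeta\in\T$, where $\zeta\mapsto\mu_\zeta$ is constant on each set of a finite measurable partition of $\T$.
\end{itemize}
To these we associate, for $t\in\R$, the functions
\begin{equation}\label{Phi}
F_t(\zeta):=F(\zeta)\int_\R e(t\tau)\,d\mu_\zeta(\tau),\qquad\Phi_t(\theta):=\int_\T F_t(\zeta)\,e(\zeta\cdot\theta)\,d\zeta.
\end{equation}

\begin{definr}\label{admissible}
These data form an {\it admissible system at scale $\la$}, with parameters $\ve,M,C$, if:
\begin{itemize}
\item[(i)] $\#Z\le\la^C$, and distinct first coordinates of points of $Z$ differ by at least $2/\la$;
\item[(ii)] $\|A(\theta)\|\le C\log\la$ and $\rank(A(\theta)-s^2I)\le M$ for all $(s,\theta)\in Z$;
\item[(iii)] $\mu_\zeta(\{|\tau|>X\})\le\la/X$ for all $\zeta\in\T$ and $X>0$;
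\item[(iv)] $\displaystyle\sum_{(s,\theta)\in Z}\int_{|t-\la s|\le1/2}|\Phi_t(\theta)|^2\,dt\ge\la^{1-\ve}|Y|$.
\end{itemize}
\end{definr}

\begin{thmnr}\label{existence}
For every $0<\ve<1$ there are $M$ and $C$ such that admissible systems with parameters $\ve,M,C$ exist at arbitrarily large scales $\la$.
\end{thmnr}

The rank of $\Lambda$ will grow like $\log\la$. It is essential that the size $2M$ of the matrices does not grow, since it determines the dimension of the counterexample.

\subsection{A prototypical case: finite fields}\label{proto}
Call a function on an abelian group {\it pure} if it is a constant multiple, possibly zero, of a character. Products of pure functions are pure. Call a family $(\psi_a)$ of functions on a finite abelian group, indexed by the elements $a$ of another abelian group, {\it free} if each Fourier coefficient of $\psi_a$ is a pure function of $a$. One should think of $a$ as time.

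Let $p\ge5$ be a prime, and write $e_p(b):=e(b/p)$. We work in the ring $\cR:=\F_p[T]/(T^5)$. For $u=\sum u_iT^i$ and $v=\sum v_iT^i$, let
$$
\langle u,v\rangle:=\sum_{i=0}^4u_iv_{4-i}
$$
be the coefficient of $T^4$ in $uv$. This bilinear form is non-degenerate, and we put $\hat g(\xi):=\sum_{u\in\cR}g(u)e_p(-\langle\xi,u\rangle)$.

The multiplicative group $U:=1+T\cR$ has odd order, so each of its elements has a unique square root in $U$. Since $p\ge5$, the formula $\log(1+b):=b-b^2/2+b^3/3-b^4/4$ defines a homomorphism from $U$ to the additive group $T\cR$. For $a\in\F_p$ and $c\in\F_p^\times$, put $t_a:=1+aT$ and
$$
g_{a,c}(u):=\begin{cases}e_p\big(c\langle t_a,\log u\rangle\big),&u\in U,\\0,&u\in\cR\setminus U.\end{cases}
$$
For fixed $u$ this is a pure function of $a$. The same is true on the Fourier side, up to one quartic factor. The computation is the standard stationary phase evaluation of a Gauss sum over a local ring (compare \cite{Od}).

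\begin{lemnr}\label{gauss}
For all $c\in\F_p^\times$ and $\xi\in\cR$, the function $a\mapsto e_p(-ca^4/12)\,\widehat{g_{a,c}}(\xi)$ is pure.
\end{lemnr}

\begin{proof}
Write $\xi=cv$, so that
$$
\widehat{g_{a,c}}(\xi)=\sum_{u\in U}e_p\big(c\,[\langle t_a,\log u\rangle-\langle v,u\rangle]\big).
$$
Replacing $u$ by $u(1+T^4)=u+T^4$ adds $1-v_0$ to the bracket. Hence the sum vanishes for all $a$ unless $v\in U$.

If $v\in U$, substitute $u=t_av^{-1}(1+b)$ with $b\in T\cR$. Since $\langle t_a,1\rangle=0$, the bracket becomes
$$
\langle t_a,\log t_a\rangle-\langle t_a,\log v\rangle+\langle t_a,\log(1+b)-b\rangle.
$$
The first term equals $-a^4/4+a^4/3=a^4/12$. The third equals $-\frac12\langle b',b'\rangle$, where
$$
b':=b\,\big(t_a(1-2b/3+b^2/2)\big)^{1/2}.
$$
The coefficient $b'_j$ is $b_j$ plus a function of $a,b_1,\dots,b_{j-1}$. Thus $b\mapsto b'$ is a bijection of $T\cR$, and
$$
\widehat{g_{a,c}}(\xi)=e_p(ca^4/12)\,e_p\big(-c\langle t_a,\log v\rangle\big)\sum_{b'\in T\cR}e_p\big(-c\langle b',b'\rangle/2\big).
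$$
The second factor is pure in $a$, and the last sum does not depend on $a$.
\end{proof}

We now take $p-1$ copies of this construction. Write the points of $\F_p^{10p-9}=\F_p\times(\cR\times\cR)^{p-1}$ as $\theta=(\theta_0,(u_\beta,v_\beta)_{\beta=1}^{p-1})$, and put
\begin{equation}\label{Gp}
G_p(\theta):=\theta_0+\sum_{\beta=1}^{p-1}\langle u_\beta,v_\beta\rangle.
\end{equation}
We also regard $G_p$ as a polynomial with integer coefficients in $10p-9$ variables. It is the sum of one variable and $5(p-1)$ products of two variables, and each variable occurs once.

\begin{propnr}[prototypical case]\label{finitefield}
For every $\kappa\in\F_p^\times$ there is a free family $(\psi_a)_{a\in\F_p}$ of non-zero functions on $\F_p^{10p-9}$ such that $\psi_a$ is supported in $\{\theta:G_p(\theta)=\kappa a^4\}$.
\end{propnr}

\begin{proof}
Put $g_a^\beta:=g_{a,12\beta\kappa}$ and
$$
\psi_a(\theta):=\one_{\{G_p(\theta)=\kappa a^4\}}\prod_{\beta=1}^{p-1}g_a^\beta(u_\beta)\,e_p\big(-\beta\langle u_\beta,v_\beta\rangle\big).
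$$
The equation $G_p(\theta)=\kappa a^4$ merely determines $\theta_0$ from the other variables, so $\psi_a\ne0$. Eliminating $\theta_0$, we find that the Fourier transform of $\psi_a$ at the frequency $(\alpha,(\xi_\beta,\eta_\beta)_\beta)$ equals
\begin{equation}\label{product}
e_p(-\alpha\kappa a^4)\prod_{\beta=1}^{p-1}\ \sum_{u,v\in\cR}g_a^\beta(u)\,e_p\big((\alpha-\beta)\langle u,v\rangle-\langle\xi_\beta,u\rangle-\langle\eta_\beta,v\rangle\big).
\end{equation}
If $\beta\ne\alpha$, the sum over $v$ forces $u=\eta_\beta/(\alpha-\beta)$, and the corresponding factor is pure in $a$. This settles the case $\alpha=0$. If $\alpha\ne0$, there remains the factor with $\beta=\alpha$, which equals
$$
p^5\,\one_{\{\eta_\alpha=0\}}\,\widehat{g_a^\alpha}(\xi_\alpha).
$$
By Lemma \ref{gauss} this is $e_p(\alpha\kappa a^4)$ times a pure function. The quartic factors cancel, and \eqref{product} is pure.
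\end{proof}

\section{Number fields and the construction of admissible systems}\label{sect:fields}

In Proposition \ref{finitefield} the number of variables exceeds the number of times. By taking tensor powers inside a number field we shall increase the number of times while keeping the number of variables fixed.

\subsection{Towers with split primes}\label{towers}
The following is a well-known consequence of the Golod--Shafarevich theorem. We recall the argument, in the form given in \cite[Section 2.1]{A+}.

\begin{lemnr}\label{tower}
For every $m\ge1$ there is an integer $\Delta\ge1$ with the following property. Given $m$ primes congruent to $1$ modulo $\Delta$, there are totally real number fields $K$ of arbitrarily large degree $k$, with $|\disc K|\le\Delta^k$, in which these primes split completely.
\end{lemnr}

\begin{proof}
Let $\Delta$ be a product of $g:=m+5$ distinct primes $\ell_i\equiv1\pmod4$. Let $\Gamma$ be the Galois group of the maximal totally real pro-$2$ extension of $\Q$ which is unramified outside the $\ell_i$. Its Frattini quotient is the Galois group of $\Q(\sqrt{\ell_1},\dots,\sqrt{\ell_g})$, so $\Gamma$ has generator rank $g$. By Shafarevich's bound, its relation rank is at most $g$ \cite[Theorems 11.5 and 11.8]{Ko}.

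By quadratic reciprocity the $m$ given primes split completely in this multiquadratic field, so their Frobenius elements lie in the Frattini subgroup. The quotient of $\Gamma$ by the closed normal subgroup which they generate has generator rank $g$ and relation rank at most $g+m<g^2/4$. By the Golod--Shafarevich theorem \cite{GS}, \cite{Ko}, such a pro-$2$ group is infinite. Its finite quotients give totally real fields of unbounded degree in which the given primes split completely. They are tamely ramified, and only at the $\ell_i$, which gives the bound on the discriminant.
\end{proof}

We now fix the parameters for the proof of Theorem \ref{existence}. Let $m:=\lceil12/\ve\rceil$, and let $\Delta$ be as in Lemma \ref{tower}. In this section $C_m$ denotes constants which depend only on $m$ and $\Delta$, and which may change from line to line. Let $P$ be large in terms of $m$ and $\Delta$. By the prime number theorem in progressions we can choose $m$ distinct primes $p\equiv1\pmod\Delta$ in $[P,2P]$. Sums and products over $p$ will run over these primes. Finally, let $K$ be a field given by Lemma \ref{tower}, whose degree $k$ is large in terms of $P$. We put
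\begin{equation}\label{parameters}
\Pi:=\prod_pp,\qquad H:=\Pi^{1/4},\qquad\la:=(5H)^k\ge P^{mk/4}.
\end{equation}
Only $k$, and with it $\la$, will tend to infinity.

By means of the real embeddings $\sigma_1,\dots,\sigma_k$ we regard the ring of integers $\cO$ of $K$ as a lattice in $\R^k$. Its covolume is $|\disc K|^{1/2}\in[1,\Delta^{k/2}]$, and $\cO^*$ is the inverse different. The norm $\prod_i\sigma_i(a)$ of a non-zero element has modulus at least $1$ on $\cO$, and at least $|\disc K|^{-1}$ on $\cO^*$. Hence
\begin{equation}\label{minima}
\|a\|_\infty\ge1\quad(0\ne a\in\cO),\qquad\|a\|_\infty\ge1/\Delta\quad(0\ne a\in\cO^*).
\end{equation}
In particular, the open unit cubes centered at the points of $\cO$ are disjoint. Comparing volumes, we obtain for $B\ge1$
\begin{equation}\label{count}
\#\{a\in\cO:\|a\|_1\le kB\}\le\frac{(k(2B+1))^k}{k!}\le(9B)^k.
\end{equation}

Let $\cA:=\{a\in\cO:\|a\|_\infty\le H\}$ and $\cB:=\{a\in\cO:\|a\|_\infty\le2H\}$. Then
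\begin{equation}\label{AB}
\#\cA\ge(H/\sqrt\Delta)^k,\qquad\#\cB\le(4H+1)^k\le\la.
\end{equation}
For the first bound, note that by averaging some translate of $[0,H]^k$ contains that many points of $\cO$, and subtract one of them from all. The second again follows by comparing volumes.

To $a\in\cO$ we associate the real time $s_a:=\sigma_1(a)/H$, which lies in $[-1,1]$ if $a\in\cA$. The lower bound for the norm gives the separation
\begin{equation}\label{separation}
\la|s_a|\ge5\qquad\text{if }0\ne a\in\cO\text{ and }\|a\|_\infty\le5H.
\end{equation}

\subsection{From congruences to an equation}\label{lift}
Let $D:=\sum_p(10p-9)\le20mP$, and consider the lattices in $\R^{kD}$
$$
\Lambda:=\prod_p\cO^{10p-9},\qquad\Lambda_0:=\prod_p(p\cO)^{10p-9}.
$$
We write $\theta=(\theta^{(p)})_p$ for the points of $\Lambda$, and $\T:=\R^{kD}/\Lambda^*$.

Choose integers $\kappa_p$ with $\kappa_p\Pi/p\equiv1\pmod p$, and let $(\psi_a^p)$ be the family given by Proposition \ref{finitefield} for $\kappa=\kappa_p$. There are $k$ prime ideals $\fp$ above $p$, each with residue field $\F_p$. For $a\in\cO$ and $\theta\in\Lambda$ we define
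$$
\psi_a(\theta):=\prod_p\prod_{\fp|p}\psi^p_{a\bmod\fp}\big(\theta^{(p)}\bmod\fp\big).
$$
By the Chinese remainder theorem, $\Lambda/\Lambda_0\cong\prod_p\prod_{\fp|p}\F_p^{10p-9}$, and $\psi_a$ is a tensor product on this group. So $(\psi_a)_{a\in\cO}$ is a free family of non-zero functions. After multiplication by a constant we have
\begin{equation}\label{expansion}
\psi_a(\theta)=\sum_{\eta\in\Lambda_0^*/\Lambda^*}c_\eta\,\chi_\eta(a)\,e(\eta\cdot\theta),\qquad\sum_\eta|c_\eta|^2=1,
\end{equation}
with characters $\chi_\eta$ of $\cO$. If $\psi_a(\theta)\ne0$, then $G_p(\theta^{(p)})\equiv\kappa_pa^4$ modulo $p\cO$ for each $p$. By the choice of $\kappa_p$, this implies that
\begin{equation}\label{remainder}
\fr(a,\theta):=\sum_p\frac{G_p(\theta^{(p)})}{p}-\frac{a^4}{\Pi}\ \in\ \cO.
\end{equation}

Next we localize $\psi_a$ without destroying its freeness. Put $L:=2P\Delta$. By \eqref{minima}, distinct points of $\Lambda_0^*$ are at distance at least $1/L$ in the sup norm. Fix once and for all a Schwartz function $W_0$ on $\R$ with $\|W_0\|_2=1$ whose Fourier transform is supported in $(-1/2,1/2)$. Let $V\ge1$ be the covolume of $\Lambda$, and put
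$$
W(v):=V^{1/2}\prod_{i=1}^{kD}L^{-1/2}W_0(v_i/L),\qquad\Psi_a(\theta):=W(\theta)\psi_a(\theta).
$$

\begin{lemnr}\label{localize}
\begin{itemize}
\item[(a)] There are a function $F_*$ on $\T$ and characters $\chi^\zeta$ of $\cO$, constant in $\zeta$ on each set of a finite measurable partition of $\T$, such that
$$
\Psi_a(\theta)=\int_\T F_*(\zeta)\chi^\zeta(a)\,e(\zeta\cdot\theta)\,d\zeta\qquad(a\in\cO,\ \theta\in\Lambda).
$$
Moreover, $\|F_*\|_2=1$ and $\|F_*\|_\infty\le(L^{1/2}\|W_0\|_1)^{kD}$.
\item[(b)] For every $a\in\cO$,
$$
\sum_{\theta\in\Lambda}|\Psi_a(\theta)|^2=1,\qquad\sum_{\theta\in\Lambda}\|\theta\|_2^2\,|\Psi_a(\theta)|^2\le C_mkP^3.
$$
\end{itemize}
\end{lemnr}

\begin{proof}
By \eqref{expansion} and Poisson summation,
$$
\sum_{\theta\in\Lambda}\Psi_a(\theta)e(-\zeta\cdot\theta)=V^{-1}\sum_{\eta\in\Lambda_0^*}c_\eta\,\chi_\eta(a)\,\widehat W(\zeta-\eta).
$$
Since $\widehat W$ is supported in an open cube of side $1/L$, the functions $\widehat W(\cdot-\eta)$ have disjoint supports. This gives the representation in (a), with $\|F_*\|_\infty\le V^{-1}\|W\|_1$, and hence the stated bound.

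If $g$ is a polynomial, then the Fourier transform of $g|W|^2$ is supported in $(-1/L,1/L)^{kD}$. This cube contains no non-zero point of $\Lambda_0^*$. Now $|\psi_a|^2$ is a combination of the exponentials $e(\eta\cdot\theta)$, $\eta\in\Lambda_0^*/\Lambda^*$, with constant term $1$. So Poisson summation gives
$$
\sum_{\theta\in\Lambda}g(\theta)|\Psi_a(\theta)|^2=V^{-1}\int_{\R^{kD}}g\,|W|^2.
$$
For $g=1$ the right-hand side is $1$, which also shows that $\|F_*\|_2=1$. For $g=\|\cdot\|_2^2$ it is $kDL^2\int v^2|W_0(v)|^2dv\le C_mkP^3$.
\end{proof}

By (b) and Markov's inequality, there is a $B$ with $1\le B\le C_mP^3$ such that
$$
\sum_{\theta\in\Theta}|\Psi_a(\theta)|^2\ge\frac12\quad\text{for all }a,\qquad\text{where }\Theta:=\{\theta\in\Lambda:\|\theta\|_2^2\le kB\}.
$$
Each of the $D$ components in $\cO$ of a point of $\Theta$ has $\ell^1$ norm at most $k\sqrt B$. Thus $\#\Theta\le(9\sqrt B)^{kD}$ by \eqref{count}.

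For real $v$ we have $|G_p(v)|\le1+|v|^2$. Hence, for $a\in\cA$ and $\theta\in\Theta$,
\begin{equation}\label{smallrem}
\|\fr(a,\theta)\|_1\le\frac{km+kB}{P}+k\le C_mkP^2.
\end{equation}
By \eqref{remainder} and \eqref{count}, $\fr(a,\theta)$ takes at most $(C_mP^2)^k$ values on the pairs $(a,\theta)\in\cA\times\Theta$ with $\Psi_a(\theta)\ne0$. For large $m$ this is only a small power of $\la$, which is the reason for using many primes. As in Behrend's construction \cite{Be}, we keep the most popular value. In view of \eqref{AB} we find an $\fr_0\in\cO$ such that
\begin{equation}\label{popular}
\sum_{(a,\theta)\in Z_0}|\Psi_a(\theta)|^2\ge\la\,(C_mP^2)^{-k},
\end{equation}
where $Z_0:=\{(a,\theta)\in\cA\times\Theta:\fr(a,\theta)=\fr_0\}$.

\subsection{Proof of Theorem \ref{existence}}\label{proofexistence}
We keep $\Lambda$ and $\T$, and put
$$
Z:=\{(s_a,\theta):(a,\theta)\in Z_0\}.
$$
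Since $\la\ge5^k$, property (i) of Definition \ref{admissible} follows from the bound for $\#\Theta$, from \eqref{AB} and from \eqref{separation}, with a constant $C$ independent of $k$. Note that $Z$ is in bijection with $Z_0$.

\medskip

\noindent{\bf The matrices.} Applying $\sigma_1$ to the equation $\fr(a,\theta)=\fr_0$, we see that
\begin{equation}\label{quartic}
s^4=\sum_p\frac{G_p(\sigma_1(\theta^{(p)}))}{p}-\sigma_1(\fr_0)\qquad\text{for all }(s,\theta)\in Z.
\end{equation}
By \eqref{Gp}, the right-hand side has the form $\alpha(\theta)\cdot\beta(\theta)$ with affine maps $\alpha,\beta:\Lambda\to\R^J$, where $J:=1+\sum_p5(p-1)$. Indeed, each quadratic monomial accounts for one coordinate, and the affine part, multiplied by $1$, for the last one. By the definition of $\Theta$ and by \eqref{smallrem}, $|\alpha|+|\beta|\le Ck$ on $\Theta$, with $C$ independent of $k$.

Let $A(\theta)$ be the operator on the exterior algebra of $\R^J$, a space of dimension $2M:=2^J$, which is the sum of exterior multiplication by $\alpha(\theta)$ and contraction with $\beta(\theta)$. Then $A$ is affine, and
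$$
\|A(\theta)\|\le|\alpha(\theta)|+|\beta(\theta)|,\qquad\operatorname{tr}A(\theta)=0,\qquad A(\theta)^2=\big(\alpha(\theta)\cdot\beta(\theta)\big)I.
$$
For $(s,\theta)\in Z$ we therefore have $A(\theta)^2=s^4I$. If $s\ne0$, then $A(\theta)$ is diagonalizable with eigenvalues $\pm s^2$, which have the same multiplicity $M$ because the trace vanishes. If $s=0$, then $A(\theta)^2=0$, so that $\rank A(\theta)\le M$. This proves (ii), and $M$ does not depend on $k$.

\medskip

\noindent{\bf The function $F$.} For bounded $g$ on $\T$ consider the seminorm
$$
\cN(g):=\Big(\sum_{(a,\theta)\in Z_0}\Big|\int_\T g(\zeta)\chi^\zeta(a)e(\zeta\cdot\theta)\,d\zeta\Big|^2\Big)^{1/2}.
$$
For $u>0$ let $Y^u:=\{|F_*|>u\}$ and $F^u:=\one_{Y^u}F_*/|F_*|$. Then $F_*=\int_0^\infty F^u\,du$, and so $\cN(F_*)\le\int_0^\infty\cN(F^u)\,du$. On the other hand, $|Y^u|\le\min(1,u^{-2})$, and Lemma \ref{localize}(a) gives
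$$
\int_0^\infty|Y^u|^{1/2}\,du\le1+\log\|F_*\|_\infty<2^{k/2}
$$
if $k$ is large. Hence for some $u$ the set $Y:=Y^u$ has positive measure and the function $F:=F^u$ satisfies $\cN(F)^2\ge2^{-k}\cN(F_*)^2|Y|$. As $\cN(F_*)^2$ is the left-hand side of \eqref{popular}, we obtain
\begin{equation}\label{flat}
\cN(F)^2\ge\la\,(C_mP^2)^{-k}\,|Y|.
\end{equation}

\medskip

\noindent{\bf The measures $\mu_\zeta$.} It remains to realize the characters $\chi^\zeta$ by real frequencies. Put
$$
d\mu_\zeta(\tau):=\frac1{\#\cB}\Big|\sum_{b\in\cB}\chi^\zeta(b)\,e(-\tau\la s_b)\Big|^2\Big(\frac{\sin\pi\tau}{\pi\tau}\Big)^2d\tau.
$$
The density is at most $\#\cB/(\pi\tau)^2$, so (iii) follows from \eqref{AB}. Expanding the square, we get
$$
\int e(t\tau)\,d\mu_\zeta(\tau)=\frac1{\#\cB}\sum_{b,b'\in\cB}\chi^\zeta(b-b')\,\big(1-|t-\la s_{b-b'}|\big)_+.
$$
Let $a\in\cA$ and $|t-\la s_a|\le1/2$. Since $\|a-b+b'\|_\infty\le5H$, \eqref{separation} shows that only the terms with $b-b'=a$ contribute. Thus
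\begin{equation}\label{realtime}
\int e(t\tau)\,d\mu_\zeta(\tau)=\rho_a\,\big(1-|t-\la s_a|\big)\,\chi^\zeta(a),
\end{equation}
where $\rho_a:=\#\{b'\in\cB:a+b'\in\cB\}/\#\cB$. The case $a=0$, $t=0$ shows that $\mu_\zeta$ is a probability measure. As $\cA+\cA\subset\cB$, we have $\rho_a\ge\#\cA/\#\cB\ge(5\sqrt\Delta)^{-k}$.

By \eqref{Phi}, \eqref{realtime} and \eqref{flat}, the left-hand side of (iv) is at least
$$
\tfrac14(25\Delta)^{-k}\cN(F)^2\ge\la\,(C_mP^2)^{-k}|Y|.
$$
The last constant $C_m$ does not depend on $P$, so we may assume that $P\ge C_m$. Then $(C_mP^2)^k\le P^{3k}\le\la^{12/m}\le\la^\ve$ by \eqref{parameters}. This proves (iv), and with it Theorem \ref{existence}.
\hfill$\Box$

\section{Random perturbations and the proof of Theorem \ref{onescale}}\label{sect:random}

Given $\ve$, let $M$ and $C$ be the constants which Theorem \ref{existence} provides for $\ve/2$. Throughout this section we fix an admissible system with parameters $\ve/2,M,C$, at a scale $\la$ which is large in terms of $\ve$ and $d$.

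\subsection{Random multipliers}\label{multipliers}
The next lemma transfers the motion of the auxiliary wave to phases which are linear in $t$. The use of many random translates of $Y$ goes back to Stein's maximal principle \cite{St61}.

\begin{lemnr}\label{random}
Let $(\zeta_\iota)$ be a finite family of points of $\T$. There are random variables $f_\iota\in\C$ and $\tau_\iota\in\R$, with $|f_\iota|\le1$ and $\Prob(|\tau_\iota|>X)\le\la/X$ for $X>0$, such that for all $t\in\R$ and all complex numbers $c_\iota$
\begin{equation}\label{domination}
\E\Big|\sum_\iota c_\iota f_\iota\,e(t\tau_\iota)\Big|^2\ge\frac1{8|Y|}\sum_{\theta\in\Lambda}|\Phi_t(\theta)|^2\,\Big|\sum_\iota c_\iota\,e(\zeta_\iota\cdot\theta)\Big|^2.
\end{equation}
\end{lemnr}

\begin{proof}
Let $J:=\lceil1/(2|Y|)\rceil$. Choose uniformly distributed points $\eta_1,\dots,\eta_J\in\T$ and signs $\epsilon_1,\dots,\epsilon_J$, all independent. Suppose that $\eta_j-\zeta_\iota\in Y$ for exactly one index $j$. Then we put $f_\iota:=\epsilon_jF(\eta_j-\zeta_\iota)$ and draw $\tau_\iota$ according to $\mu_{\eta_j-\zeta_\iota}$. Otherwise we put $f_\iota:=0$ and $\tau_\iota:=0$. The tail bound follows from property (iii).

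The conditional expectation of $\sum_\iota c_\iota f_\iota e(t\tau_\iota)$, given all the $\eta_j$ and $\epsilon_j$, is $\sum_j\epsilon_jS_j$, where
$$
S_j:=\sum_\iota c_\iota F_t(\eta_j-\zeta_\iota)\prod_{i\ne j}\one_{\T\setminus Y}(\eta_i-\zeta_\iota).
$$
By Jensen's inequality and the orthogonality of the signs, the left-hand side of \eqref{domination} is at least $\sum_j\E|S_j|^2$. Moreover,
$$
\E(S_j\,|\,\eta_j)=(1-|Y|)^{J-1}\,\Gamma(\eta_j),\qquad\Gamma(\eta):=\sum_\iota c_\iota F_t(\eta-\zeta_\iota),
$$
and $(1-|Y|)^{J-1}\ge1-(J-1)|Y|\ge1/2$. A second application of Jensen's inequality gives $\sum_j\E|S_j|^2\ge\frac J4\|\Gamma\|_2^2$. Finally,
$$
\int_\T\Gamma(\eta)e(\eta\cdot\theta)\,d\eta=\Phi_t(\theta)\sum_\iota c_\iota\,e(\zeta_\iota\cdot\theta),
$$
and \eqref{domination} follows from Parseval's identity.
\end{proof}

\subsection{Compressed waves}\label{compressed}
Let $\ell:=\lfloor\nu/(4M)\rfloor$. We group the first $4M\ell$ coordinates of $x$ into blocks $x_i',x_i''\in\R^{2M}$, $1\le i\le\ell$, and those of $y$ in the same way. Put
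$$
S(x):=\sum_{i=1}^\ell x_i'\cdot x_i'',\qquad B_\theta(y):=\sum_{i=1}^\ell y_i'\cdot A(\theta)y_i''.
$$
Fix a non-zero $u_0\in C_c^\infty((0,1)^d)$ with $0\le u_0\le1$, and define
$$
u_{t,\theta}(z):=u_0(z)\,e\big(\la S(x)+\la B_\theta(y)+t\phi_0(z)\big),
$$
where $\phi_0(z)=x\cdot y+|w|^2$ is the unperturbed phase.

\begin{lemnr}\label{box}
For every $(s,\theta)\in Z$ there is a rectangular box $\Omega_{s,\theta}\subset\R^d$, centered at the origin and of diameter $\lesssim\la\log\la$, such that $|\Omega_{s,\theta}|\le\la^{d-\nu/2+2M+1}$ and
$$
\|\check u_{t,\theta}\|_{L^2(\Omega_{s,\theta})}\ge\tfrac12\|u_0\|_2\qquad\text{whenever }|t-\la s|\le1/2.
$$
\end{lemnr}

\begin{proof}
The quadratic form $S+B_\theta+s\phi_0$ is the direct sum of $\ell$ copies of the form \eqref{square}, with $A=A(\theta)$, and of a form in the remaining variables. Each copy has $8M$ variables and, by property (ii), rank at most $4M+2M$. Hence there is an orthonormal basis $v_1,\dots,v_d$ of $\R^d$ whose first $2M\ell\ge\nu/2-2M$ vectors lie in the kernel of the Hessian of $S+B_\theta+s\phi_0$.

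The phase of $u_{t,\theta}$ equals $\la(S+B_\theta+s\phi_0)+(t-\la s)\phi_0$. Therefore $\|\partial_{v_i}u_{t,\theta}\|_2\lesssim R_i$, where $R_i:=1$ for $i\le2M\ell$ and $R_i:=\la\log\la$ otherwise. By Plancherel's theorem and Chebyshev's inequality, at least a quarter of $\|\check u_{t,\theta}\|_2^2=\|u_0\|_2^2$ comes from the box
$$
\Omega_{s,\theta}:=\{\xi:|\xi\cdot v_i|\le C'R_i\text{ for all }i\},
$$
if $C'=C'(\ve,d)$ is large enough. Its volume is $\lesssim(\la\log\la)^{d-\nu/2+2M}$, which gives the claim for large $\la$.
\end{proof}

We put
$$
\Omega:=\bigcup_{(s,\theta)\in Z}\Omega_{s,\theta}\times[\la s-1/2,\la s+1/2].
$$
Then $\Omega\subset B_{\la^2}$. By property (i), $|\Omega|\le\la^{d-\nu/2+C_0}$, where $C_0:=C+2M+1$ depends only on $\ve$.

\subsection{The choice of $h$ and $f$}\label{choice}
Divide $[0,1]^\nu$ into cubes of side $1/\lceil\la^2\rceil$, with centers $y_\iota$. Let $U_\iota$ be the concentric cubes whose sides are shorter by the factor $1-c$, where $c=c(d)>0$ is small. Fix a real function $b\in C_c^\infty((-\frac12,\frac12)^\nu)$ which equals $1$ on $[-\frac{1-c}2,\frac{1-c}2]^\nu$.

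Since $A$ is affine, there are points $\zeta_\iota\in\T$ with
$$
e(\zeta_\iota\cdot\theta)=e\big(\la B_\theta(y_\iota)-\la B_0(y_\iota)\big)\qquad\text{for all }\theta\in\Lambda.
$$
Let $f_\iota$ and $\tau_\iota$ be the random variables which Lemma \ref{random} associates to these points. We define
\begin{gather*}
g_\iota(z):=u_0(z)\,\one_{U_\iota}(y)\,e\big(\la S(x)+\la B_0(y_\iota)\big),\\
f:=\sum_\iota f_\iota g_\iota,\qquad h(y):=\sum_\iota\tau_\iota\,b\big(\lceil\la^2\rceil(y-y_\iota)\big).
\end{gather*}
Then $|f|\le1$. As $h=\tau_\iota$ on $U_\iota$, we have $\ext_hf(\xi,t)=\sum_\iota f_\iota\,e(t\tau_\iota)\,\ext_0g_\iota(\xi,t)$. We apply \eqref{domination} with $c_\iota=\ext_0g_\iota(\xi,t)$ and obtain, for all $(\xi,t)$,
\begin{equation}\label{pointwise}
\E|\ext_hf(\xi,t)|^2\ge\frac1{8|Y|}\sum_{\theta\in\Lambda}|\Phi_t(\theta)|^2\,|\check v_{t,\theta}(\xi)|^2,
\end{equation}
where
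$$
v_{t,\theta}(z):=u_0(z)\sum_\iota\one_{U_\iota}(y)\,e\big(\la S(x)+\la B_\theta(y_\iota)+t\phi_0(z)\big).
$$

If $(s,\theta)\in Z$, then $\la|B_\theta(y)-B_\theta(y_\iota)|\lesssim\la^{-1}\log\la$ on $U_\iota$, by property (ii). The complement of $\bigcup_\iota U_\iota$ in $[0,1]^\nu$ has measure at most $\nu c$. Hence $\|v_{t,\theta}-u_{t,\theta}\|_2\le\frac14\|u_0\|_2$ if $c$ is small and $\la$ is large, and Lemma \ref{box} yields
$$
\|\check v_{t,\theta}\|_{L^2(\Omega_{s,\theta})}\ge\tfrac14\|u_0\|_2\qquad\text{for }|t-\la s|\le1/2.
$$
We now integrate \eqref{pointwise} over $\Omega$. For fixed $\theta$, the time intervals belonging to different points $(s,\theta)\in Z$ are disjoint by property (i). So property (iv) gives
\begin{equation}\label{expectation}
\E\int_\Omega|\ext_hf|^2\ge\frac{\|u_0\|_2^2}{128\,|Y|}\sum_{(s,\theta)\in Z}\int_{|t-\la s|\le1/2}|\Phi_t(\theta)|^2\,dt\gtrsim\la^{1-\ve/2}.
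\end{equation}

It remains to control the size of $h$. There are $\lesssim\la^{2\nu}\le\la^d$ cubes, so the event $\max_\iota|\tau_\iota|>\la^{d+3}$ has probability $\lesssim\la^{-2}$. By Plancherel's theorem in $\xi$, we always have $\int_\Omega|\ext_hf|^2\le2\la+1$. This event therefore contributes $\lesssim\la^{-1}$ to the expectation in \eqref{expectation}. Consequently, for large $\la$ there is an outcome with
$$
\int_\Omega|\ext_hf|^2\ge\la^{1-\ve}\qquad\text{and}\qquad\max_\iota|\tau_\iota|\le\la^{d+3}.
$$
The summands of $h$ have disjoint supports in $(0,1)^\nu$, so that $\|h\|_{C^N}\le C_{d,N}\la^{d+3+2N}$. This proves Theorem \ref{onescale}.
\hfill$\Box$

\section{Passage to a single hypersurface and proof of Theorems \ref{mainresult} and \ref{general}}\label{sect:glue}

Let $C_\ve:=2C_0(\ve)$, and let $d,\nu$ be as in Theorem \ref{general}. For each of the scales $\la$ in Theorem \ref{onescale}, we denote the corresponding functions by $h_\la$ and $f_\la$. By H\"older's inequality and \eqref{concentration}, for $2\le r<\infty$,
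\begin{equation}\label{Lr}
\int_{B_{\la^2}}|\ext_{h_\la}f_\la|^r\ge\la^{(1-\ve)r/2}\,|\Omega|^{1-r/2}\ge\la^{\gamma(r)},
\end{equation}
where
$$
\gamma(r):=1-\ve-\Big(\frac r2-1\Big)\Big(d-\frac\nu2+C_0\Big).
$$
Observe that $\gamma(r)>0$ if and only if $r<r_1$. In particular, $\gamma_0:=\gamma(r_0)>0$.

We shall place small copies of the functions $h_\la$ in the cubes $[2^{-j},2^{1-j}]^\nu$, $j\ge1$, whose interiors are disjoint. Let $\mathbf e:=(1,\dots,1)\in\R^\nu$.

\begin{lemnr}\label{scaling}
Let $\la$ be large, $j\ge1$ and $0<\de\le2^{-j}$. Suppose that $h$ is continuous and that $h(y)=\de\,h_\la(2^jy-\mathbf e)$ on $[2^{-j},2^{1-j}]^\nu$. Then, for $r_0\le r<\infty$,
\begin{align}
\|\ext_h\|^r_{L^q(Q)\to L^r(\R^n)}&\ge\la^{\gamma(r)}\qquad\text{if }d/q'=(d+2)/r,\label{online}\\
\|\ext_h\|^r_{L^\infty(Q)\to L^r(B_{\la^3/\de})}&\ge2^{-d-j\nu}\,\de^{d(r-r_0)/2}\,\la^{\gamma(r)}.\label{offline}
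\end{align}
\end{lemnr}

\begin{proof}
Consider the diagonal map $L(x,y,w):=(2^j\de x,2^{-j}y,\de^{1/2}w)$. Its determinant is $\de^{d/2}$, its diagonal entries lie in $[\de,1]$, and $\phi_0(Lz)=\de\phi_0(z)$. Let $z_0=(x_0,2^{-j}\mathbf e,w_0)$ be any point with $z_0+LQ\subset Q$, and let $v:=\nabla\phi_0(z_0)$. For $z\in Q$ we have
$$
\phi_h(z_0+Lz)=\phi_0(z_0)+v\cdot Lz+\de\,\phi_{h_\la}(z).
$$
Define $f^{z_0}$, supported in $z_0+LQ$, by $f^{z_0}(z_0+Lz):=f_\la(z)$. Then
$$
|\ext_hf^{z_0}(\xi,t)|=\de^{d/2}\,\big|\ext_{h_\la}f_\la\big(L(\xi+tv),\de t\big)\big|.
$$
The map $(\xi,t)\mapsto(L(\xi+tv),\de t)$ has determinant $\de^{d/2+1}$. Since $|v|\lesssim1$, the preimage of $B_{\la^2}$ lies in $B_{\la^3/\de}$. So \eqref{Lr} gives
\begin{equation}\label{onecopy}
\int_{B_{\la^3/\de}}|\ext_hf^{z_0}|^r\ge\de^{dr/2-(d+2)/2}\,\la^{\gamma(r)}.
\end{equation}
We have $\|f^{z_0}\|_q^r\le\de^{dr/(2q)}$, and on the scaling line $dr/(2q)=dr/2-(d+2)/2$. This proves \eqref{online}.

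By varying $x_0$ and $w_0$ we obtain
$$
\lfloor2^{-j}/\de\rfloor^\nu\,\lfloor\de^{-1/2}\rfloor^{d-2\nu}\ge2^{-d-j\nu}\de^{-d/2}
$$
boxes $z_0+LQ\subset Q$ with disjoint interiors. Let $f$ be the sum of the corresponding functions $f^{z_0}$, with independent random signs. Then $\|f\|_\infty\le1$ and, since $r\ge2$,
$$
\E|\ext_hf|^r\ge\Big(\sum_{z_0}|\ext_hf^{z_0}|^2\Big)^{r/2}\ge\sum_{z_0}|\ext_hf^{z_0}|^r.
$$
We integrate and use \eqref{onecopy}. Since $dr_0/2=d+1$, this gives \eqref{offline}.
\end{proof}

\noindent{\it Proof of Theorem \ref{general}.} Put $N_j:=j$ for part (a), and $N_j:=N$ for part (b). For scales $\la_j\to\infty$ from Theorem \ref{onescale}, still to be chosen, let
$$
\de_j:=\la_j^{-(d+4+2N_j)},\qquad h^j(y):=\de_j\,h_{\la_j}(2^jy-\mathbf e),\qquad h:=\sum_{j\ge1}h^j.
$$
Then $\|h^j\|_{C^{N_j}}\le C_{d,N_j}2^{jN_j}\la_j^{-1}$. We take $\la_j$ so large that Lemma \ref{scaling} applies and
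$$
\|h^j\|_{C^{N_j}}\le2^{-j},\qquad\de_j\le2^{-j},\qquad2^{-d-j\nu}\ge\la_j^{-\gamma_0/2}.
$$
The function $h^j$ is supported in the open cube $(2^{-j},2^{1-j})^\nu$. Hence $h$ satisfies the hypothesis of Lemma \ref{scaling} for every $j$, with $\la=\la_j$ and $\de=\de_j$.

In case (a) the series converges in every $C^N$, so that $h\in C_c^\infty(\R^\nu)$. If $r_0<r<r_1$, then $\la_j^{\gamma(r)}\to\infty$, and \eqref{online} shows that $\ext_h$ is unbounded at the corresponding point of the scaling line. Next, put $R_j:=\la_j^3/\de_j=\la_j^{d+7+2j}$. By \eqref{offline},
$$
\|\ext_h\|_{L^\infty(Q)\to L^{r_0}(B_{R_j})}\ge\la_j^{\gamma_0/(2r_0)}.
$$
For fixed $j$, the right-hand side is a fixed positive power of $R_j$. Since $\omega(R)=R^{o(1)}$, it exceeds $j\,\omega(R_j)$ if $\la_j$ has been chosen large enough. This proves \eqref{subpoly}.

In case (b) the series converges in $C^N$, and it is locally finite away from the origin. By \eqref{offline},
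$$
\|\ext_h\|^r_{L^\infty(Q)\to L^r(\R^n)}\ge\la_j^{\gamma(r)-\gamma_0/2-d(d+4+2N)(r-r_0)/2}\qquad\text{for all }j.
$$
The exponent is an affine function of $r$ which equals $\gamma_0/2$ at $r=r_0$, and whose slope has modulus $\lesssim N$. It is therefore positive for $r_0\le r<r_0+c/N$, and $\ext_h$ is unbounded for these $r$.
\hfill$\Box$

\medskip

\noindent{\it Proof of Theorem \ref{mainresult}.} We apply Theorem \ref{general} with $\ve/3<1/4$ in place of $\ve$, and with $\nu=\lfloor d/2\rfloor$. Its hypothesis holds for large $n$, and as $n\to\infty$,
$$
n(r_1-2)\to\frac83\Big(1-\frac\ve3\Big)>\frac83-\ve.
$$
Both assertions follow.
\hfill$\Box$

\end{document}
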